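\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\MM}{\mathbb M}
\newcommand{\bN}{\boldsymbol N}
\newcommand{\bv}[1]{\boldsymbol{#1}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fd}{\mathfrak d}
\DeclareMathOperator{\meas}{meas}
\numberwithin{equation}{section}

\begin{document}

\title[Asymptotics for generalized multiplication tables]{An asymptotic formula for the number of integers in a generalized multiplication table}
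\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A_{k+1}(N_1,\dots,N_{k+1})$ count the distinct products $n_1\cdots n_{k+1}$ with $n_i\le N_i$. Koukoulopoulos found the order of magnitude of this quantity for all side lengths when $k\le5$, and under a condition on the side lengths when $k\ge6$. We turn his estimate into an asymptotic formula, valid uniformly as the shortest side tends to infinity, and we relax his condition to one that is essentially necessary for a main term of that size. In particular, we obtain an asymptotic formula for tables of every shape in dimension at most six. When the sides are well separated, the leading constant is a product of a Gamma value, an arithmetic factor, and fractional moments of densities of random Bernoulli convolutions. The same results hold for the number of integers with a localized factorization.
\end{abstract}

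\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The multiplication table problem with unequal sides}
For a vector $\bN=(N_1,\dots,N_{k+1})$ let
$$A_{k+1}(\bN)=|\{n_1\cdots n_{k+1}:n_i\le N_i\ (1\le i\le k+1)\}|.$$
Estimating $A_2(N,N)$ is the multiplication table problem of Erd\H os \cite{E1}. Following work of Erd\H os \cite{E2} and Tenenbaum \cite{T}, Ford \cite{F1} proved that
$$A_2(N,N)\asymp\frac{N^2}{(\log N)^{Q(1/\log2)}(\log\log N)^{3/2}},\qquad Q(u)=u\log u-u+1.$$
Koukoulopoulos treated cubes of any dimension in \cite{K1} and tables with unequal sides in \cite{K2}. These results are obtained by studying
$$H^{(k+1)}(x,\bv y,2\bv y)=|\{n\le x:d_1\cdots d_k\mid n\text{ for some }d_i\in(y_i,2y_i]\}|.$$
We write $H_{k+1}(\bN)$ for this quantity when $\bv y=(N_1,\dots,N_k)$ and $x=N_1\cdots N_{k+1}$.

Recently Green and Sawhney \cite{GS} proved an asymptotic formula, containing a periodic factor, for the permutation analogue of the case $k=1$, and they announced one for $A_2(N,N)$. The subject of this paper is the asymptotic problem in higher dimensions, with sides whose sizes may be completely unrelated.

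Put $m=k+1$. Given $6\le N_1\le\dots\le N_m$, set $t_0=0$ and
$$t_i=\log\log N_i,\qquad \ell_i=t_i-t_{i-1},\qquad q_i=k+2-i\qquad(1\le i\le m),\qquad T=t_k.$$
Define $\alpha=\alpha(\bN)$ by
$$\sum_{i=1}^k\ell_i\mu_i=0,\qquad\text{where}\quad\mu_i=q_i^\alpha\log q_i-q_i+1,$$
and let
$$I=\sum_{i=1}^k\ell_iQ(q_i^\alpha),\qquad\beta=\min_{1\le i\le k}\min\Big\{1,\frac{(1+t_{i-1})(1+T-t_i)}{1+\ell_i}\Big\}.$$
The following is \cite[Theorems 1.1 and 1.5]{K2}, together with \cite{F1} when $k=1$. The numbers $\ell_i$ used there differ from ours by $O(1)$, which changes $I$ by $O(1)$ and $\alpha$ by $O(1/T)$.

\begin{thm}[Ford, Koukoulopoulos]\label{known}
For $k\ge1$ and $6\le N_1\le\dots\le N_m$ we have
$$A_{k+1}(\bN)\ll_kN_1\cdots N_m\,\beta T^{-1/2}e^{-I}.$$
This is the true order of magnitude if $k\le5$. It is also the true order if $\epsilon>0$ is fixed, $N_1$ is large and
\begin{equation}\label{old}
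\alpha\ge1+\epsilon-\frac1{\log m}\log\frac{m\log m-2\log2}{m-2}.
\end{equation}
\end{thm}

An asymptotic formula needs a more precise version of $\beta T^{-1/2}$. Let $u_0=0$ and
$$u_i=-\sum_{h=1}^i\ell_h\mu_h,\qquad\sigma_i^2=\ell_iq_i^\alpha\log^2q_i\quad(1\le i\le k),\qquad\sigma^2=\sum_{i=1}^k\sigma_i^2.$$
Then set
$$B=\prod_{i=1}^k\Big(1-\exp\Big\{-\frac{2(1+u_{i-1})(1+u_i)}{\sigma_i^2}\Big\}\Big),\qquad\Phi(\bN)=\frac B\sigma e^{-I},$$
where a factor with $\sigma_i=0$ is read as $1$. We shall see that $u_i\ge0$ and $B\asymp\beta$. Finally, the \emph{shape} of $\bN$ is the point
$$\omega(\bN)=\Big(\alpha,\ \Big(\frac{N_j}{N_{j+1}}\Big)_{j\le k},\ \Big(\frac{\log N_j}{\log N_{j+1}}\Big)_{j\le k},\ \frac{t_1+\dots+t_k}{\log m}\bmod1\Big)$$
of the compact space $\mathbb X_k=[0,1]^{2k+1}\times\R/\mathbb Z$.

\begin{thm}\label{small}
Let $1\le k\le5$. There are continuous functions $C_A,C_H:\mathbb X_k\to(0,\infty)$ such that, as $N_1\to\infty$,
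\begin{equation}\label{asym}
\frac{A_{k+1}(\bN)}{N_1\cdots N_m}\sim C_A(\omega(\bN))\Phi(\bN),\qquad\frac{H_{k+1}(\bN)}{N_1\cdots N_m}\sim C_H(\omega(\bN))\Phi(\bN),
\end{equation}
uniformly for all $N_1\le N_2\le\dots\le N_m$.
\end{thm}

\subsection{Main results}
Theorem \ref{small} is a special case of a result for all $k$. Put
$$f(q,r)=q^{\alpha-1}r\log r-r+1,\qquad\Delta_j=\sum_{i<j}\ell_i\big(f(q_i,q_i)-f(q_i,q_j)\big)\quad(2\le j\le k).$$

\begin{thm}\label{main}
Fix $k\ge1$ and $\epsilon>0$.

\textup{(a)} There are continuous functions $C_A,C_H:\mathbb X_k\to(0,\infty)$ such that \eqref{asym} holds as $N_1\to\infty$, uniformly for all $N_1\le\dots\le N_m$ satisfying
\begin{equation}\label{cond}
\Delta_j\ge\epsilon t_{j-1}\qquad(2\le j\le k).
\end{equation}

\textup{(b)} If instead $\Delta_j\le-\epsilon t_{j-1}$ for some $j$, then both $A_{k+1}(\bN)$ and $H_{k+1}(\bN)$ are $o(N_1\cdots N_m\Phi(\bN))$, uniformly as $N_1\to\infty$.
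\end{thm}

We check in Subsection \ref{compare} that \eqref{cond} always holds when $k\le5$, that it follows from \eqref{old}, and that it can hold when \eqref{old} fails. Thus part (a) gives an asymptotic formula in the whole range of the lower bound of \cite{K2}, and beyond it. Part (b) shows that \eqref{cond} is the right condition, up to the margin $\epsilon$. It also confirms the heuristic prediction of \cite[\S2.2]{K2} that the upper bound in Theorem \ref{known} is not always sharp. When $k\ge6$ and \eqref{cond} fails we do not obtain an asymptotic formula.

The proof expresses $C_A$ and $C_H$ through the limit of the expectations \eqref{CLK}. For well separated sides this expression simplifies, and the periodic coordinate of $\omega$ drops out. The two counting problems correspond to the windows
\begin{gather*}
\cW_A=(-\infty,0]^m,\\
\cW_H=\{\bv w\in\R^m:0<w_j\le\log2\ (j\le k),\ w_1+\dots+w_m\le0\}.
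\end{gather*}
For a window $\cW$, let $\lambda_\cW(n,z)$ be the volume, measured in the first $k$ coordinates, of the section of
$$\bigcup_{n_1\cdots n_m=n}\big(\cW-(\log n_1,\dots,\log n_m)\big)$$
by the hyperplane $w_1+\dots+w_m=z-\log n$. Put
$$V_\cW(\alpha)=\lim_{y\to\infty}\frac1{(\log y)^{m^\alpha}}\sum_{P^+(n)\le y}\frac1n\int_\R e^z\lambda_\cW(n,z)^\alpha\,dz.$$
For $\cW=\cW_H$ the integral equals $L^{(k+1)}(n,1,\dots,1)^\alpha$ in the notation of \cite{K2}. Next, let $\Pi$ be a Poisson process on $(0,1]$ of intensity $q^\alpha dx/x$. Keep each of its points independently with probability $1/q$, let $Y$ be the sum of the points kept, and put
$$\Upsilon_q(\alpha)=\EE\Big[\Big(\lim_{h\to0^+}\frac{\PP(1-h\le Y\le1\mid\Pi)}h\Big)^\alpha\Big].$$

\begin{thm}\label{explicit}
Fix $k\ge2$ and $\epsilon>0$. Suppose that $\ell_i\ge\epsilon T$ for $1\le i\le k$ and, if $k\ge6$, that \eqref{cond} holds. Then the limits above exist and, as $N_1\to\infty$ and $\ell_m\to\infty$,
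$$\frac{A_{k+1}(\bN)}{N_1\cdots N_m}\sim\frac{e^{-\gamma}\Gamma(1-\alpha)}{\alpha\sqrt{2\pi}}\,V_{\cW_A}(\alpha)\prod_{q=2}^{k+1}\Upsilon_q(\alpha)\cdot\frac{e^{-I}}\sigma,$$
where $\gamma$ is Euler's constant. The same holds for $H_{k+1}(\bN)$, with $\cW_H$ in place of $\cW_A$.
\end{thm}

\subsection{Outline of the paper}
Section \ref{heur} explains the form of the results and compares \eqref{cond} with \eqref{old}. In Section \ref{model} we pass to a Poisson model, using a coupling like that of Arratia \cite{A}. Section \ref{walk} treats a random walk below a barrier, whose role in these problems was discovered by Ford \cite{F1}. Section \ref{pairs} classifies pairs of factorizations by means of a spanning forest, a variant of the triangular systems in \cite[\S7]{K2}. Section \ref{poisson} contains the central step, a Poisson approximation, and Section \ref{completion} completes the proofs.

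Two features of our argument are taken from the two-colour setting of Green and Sawhney \cite{GS}: the repulsion of the walk from its barrier, and the description of the answer by a Poisson law whose mean combines a statistic of the small parts with one of the large parts. We derive the Poisson law from second moments alone, by giving the logarithms of many primes a small Gaussian perturbation. Biskup and Louidor \cite{BL} used a related device for the Gaussian free field.

\subsection{Notation}
We write $P^+(n)$ for the largest prime factor of $n$, $\tau_m$ for the $m$-fold divisor function, and $v_j=\log N_j$. The interval $(t_{i-1},t_i]$ is the $i$-th \emph{range}, and $q(s)=q_i$ on it. Also,
$$d(s)=\min_{0\le j\le m}|s-t_j|,\qquad\delta(s)=\min\{s,T-s\},\qquad\cZ_K=\{s\in[0,t_m]:d(s)\le K\}.$$
The letters $c$ and $C$ denote positive constants that may change from line to line.

From Section \ref{model} on, $\bN$ runs through a sequence and $o(1)$ refers to that sequence. Implied constants may depend on $k$, $\epsilon$, the sequence and the window. We use parameters $L,G,J,R,K$, each large in terms of the preceding ones and all independent of $\bN$. The symbol $o_K(1)$ denotes a quantity whose absolute value satisfies $\lim_{K\to\infty}\limsup_{\bN}=0$ when the preceding parameters are fixed, and similarly for the other parameters.

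\section{Heuristic arguments}\label{heur}

\subsection{The basic picture}
This subsection is only motivation. Attach the time $\log\log p$ to each prime factor $p$ of $n$. A factorization $n=n_1\cdots n_m$ is then a colouring of these times, with $q(s)$ colours available at time $s$. The primes up to time $s$ generate a collection of vectors $(\log n_1,\dots,\log n_k)$. Let $e^{X(s)}$ be their number divided by the volume of the box in which they lie. The integers in the table are mostly those with $X(T)=O(1)$ and $\max X=O(1)$, and these have density of order $\Phi$.

For such $n$, two factorizations that land near the target should either differ only in the small primes or look independent. The number of clusters that hit the target should then be Poisson with mean $e^{X(T)}\Lambda\rho$, where $\Lambda$ depends on the small primes and $\rho$ on the primes near the times $t_j$.

With three or more colours there is another possibility: two factorizations may share $n_1,\dots,n_{j-1}$ and be independent otherwise. A factorization has about $e^{-\Delta_j}$ such partners near the target. They are therefore absent under \eqref{cond}, while they cause heavy clustering in the situation of Theorem \ref{main}(b).

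\subsection{Analysis of condition \eqref{cond}}\label{compare}
For real $q>r\ge1$ put
$$\theta(q,r)=\frac1{\log q}\log\frac{q\log q-r\log r}{q-r},$$
so that
\begin{equation}\label{ftheta}
f(q,q)-f(q,r)=(q-r)\big(q^{\alpha-1+\theta(q,r)}-1\big).
\end{equation}
The next lemma extends \cite[Lemmas 2.2 and 8.2]{K2}.

\begin{lemma}\label{theta}
The function $\theta$ is positive, strictly increasing in $r$, and strictly decreasing in $q$.
\end{lemma}

\begin{proof}
The quotient $F=(q\log q-r\log r)/(q-r)$ is the mean of $1+\log x$ over $[r,q]$, which gives the first two claims. Write $q=re^s$, so that $F=\log r+h(s)$ with $h(s)=s/(1-e^{-s})$. We have $h(0^+)=1$, $0<h'<1$ and $(\log h)''=(2\sinh(s/2))^{-2}-s^{-2}<0$. Hence $sh'<h\log h$, and
$$F\log F\ge h\log h+\log r>h'(s)(s+\log r).$$
This says that $\log F/(s+\log r)$ has negative derivative in $s$.
\end{proof}

Fix $r$. By \eqref{ftheta} and the lemma, as $i$ increases subject to $q_i>r$, the numbers $f(q_i,q_i)-f(q_i,r)$ are first negative, then zero at most once, and then positive; any of these stages may be missing. We call this the \emph{sign rule}. For $r=1$ these numbers are the $\mu_i$. It follows that $u_i\ge0$ and
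$$0<1-\theta(2,1)\le\alpha\le1-\theta(m,1)<1.$$

Condition \eqref{old} reads $\alpha\ge1-\theta(m,2)+\epsilon$. Since $\theta(q,r)\ge\theta(m,2)$ for $2\le r<q\le m$, it makes each bracket in the definition of $\Delta_j$ at least $3^\epsilon-1\ge\epsilon$. So \eqref{old} implies \eqref{cond}. Numerically,
$$\theta(7,2)\approx0.460,\qquad\theta(2,1)\approx0.471,\qquad\theta(6,2)\approx0.475,\qquad\theta(7,3)\approx0.487.$$
Hence \eqref{cond} holds with an absolute $\epsilon$ when $k\le5$, and Theorem \ref{small} follows from Theorem \ref{main}.

Now let $k=6$ and let $\ell_6/t_5$ be large. Then $\alpha$ is close to $1-\theta(2,1)$, so \eqref{old} fails. If $\ell_5/t_4$ is also large, then \eqref{cond} still holds. If instead $N_1=\dots=N_5$, then Theorem \ref{main}(b) applies.

\section{A Poisson model and a local-to-global estimate}\label{model}

\subsection{Auxiliary results}
Let $\bN$ run through a sequence with $N_1\to\infty$ and $\omega(\bN)\to\omega^*$. Each $\ell_i$ then tends either to a finite limit or to infinity; in the second case we call the range \emph{long}. The first range is long.

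Let $\mu_i^*=\lim\mu_i$. By the sign rule at most one $i\le k$ has $\mu_i^*=0$, and we call that range \emph{critical}. Let $a$ and $b$ be the total lengths of the ranges with $\mu_i^*<0$ and with $\mu_i^*>0$, respectively. Thus either $a=0$ or $a\to\infty$. The function
$$g(s)=-\int_0^sf(q(u),q(u))\,du\qquad(0\le s\le T)$$
is nonnegative and satisfies $g(t_i)=u_i$. Moreover $g(s)\asymp s$ on $[0,a]$, $g(s)\asymp T-s$ on $[T-b,T]$, and $g$ is linear with slope $o(1)$ in between. After passing to a subsequence we are in one of two cases:
$$\text{Case I: }\ ab/T\to\infty;\qquad\qquad\text{Case II: }\ ab=O(T).$$
Let $B^*$ be the factor of $B$ that belongs to the critical range, with $B^*=1$ if there is none.

\begin{lemma}\label{B}
In Case I we have $a,b\to\infty$ and $B^*\to1$. In Case II there is a critical range, $a+b=o(T)$, and $B^*\asymp(1+a)(1+b)/T$. In both cases $B\asymp\beta$, and $B^*/B$ tends to a limit $c^*\in(0,\infty)$ that depends only on $\omega^*$.
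\end{lemma}

\begin{proof}
We have $g(a)\asymp a$, $g(T-b)\asymp b$ and $g(a)-g(T-b)=o(T)$. In Case II also $\min\{a,b\}\ll\sqrt T$. The first two sentences follow.

If $\mu_1^*<0$, the first factor of $B$ has a positive limit, because $u_1=-\mu_1\ell_1$. If $i>1$ and $\mu_i^*<0$, then $u_{i-1}\to\infty$ and $u_i\gg\ell_i$, so the $i$-th factor tends to $1$. If $\mu_i^*>0$, then $u_{i-1}=u_i+\mu_i\ell_i$, and $u_i$ has a limit in $[0,\infty]$ determined by $\omega^*$. So this factor also has a positive limit determined by $\omega^*$. Hence $c^*$ exists, and $B\asymp B^*\gg\beta$. Finally, $B\ll\beta$ because $u_{i-1}\ll t_{i-1}$ and $u_i\ll T-t_i$.
\end{proof}

Note that $I=\max_{0\le s\le1}\sum_{i\le k}\ell_i(1+s(q_i-1)-q_i^s)$. Therefore $\log(\beta T^{-1/2}e^{-I})$ is a Lipschitz function of the $t_j$. We deduce from Theorem \ref{known} that, for real $D_j\ge1$ with product $D$,
\begin{equation}\label{tail}
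A_{k+1}(2N_1/D_1,\dots,2N_m/D_m)\ll D^{-1}(\log3D)^C\,N_1\cdots N_m\Phi.
\end{equation}
Indeed, the left side vanishes unless all arguments are at least $1$. In that case multiply them by $6$ and sort them; the resulting $t_j$ differ from the original ones by at most $\log\log3D+O(1)$.

\subsection{The model}
For $\cW\subset\R^m$ put
$$\cA(\cW)=\{n_1\cdots n_m:(\log(n_j/N_j))_{j\le m}\in\cW\}.$$
Thus $A_{k+1}(\bN)=|\cA(\cW_A)|$ and $H_{k+1}(\bN)=|\cA(\cW_H)|$.

Let $c_M$ be the constant in Mertens' estimate for $\sum1/p$. If $\log x+c_M>0$, let $p(x)$ be the least prime $p$ with $\sum_{p'\le p}1/p'\ge\log x+c_M$; otherwise put $p(x)=1$. The set where $p(x)=p$ has measure $1/p$ with respect to $dx/x$. By the prime number theorem, $\log p(x)=x+O(1/x)$ for $x\ge1$.

Fix a Lipschitz probability density $\varphi$ on $\R$ that is positive exactly on $(2,3)$. Take a Poisson process of rate $1$ on $\R$, and give each of its points $\tau$ the \emph{mark} $x_\tau=e^\tau\xi_\tau$, where the $\xi_\tau$ are independent with density $\varphi$. The marks form a Poisson process of intensity $dx/x$. The advantage of this construction is that, given the points, the marks are independent and have Lipschitz densities. Let $Y_{p,j}$ be further independent Poisson variables with means $1/(jp^j)$, and put
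$$\fn=\prod_{0<\tau\le t_m}p(x_\tau),\qquad\fd=\prod_{\tau\le0}p(x_\tau)\prod_p\prod_{j\ge2}p^{jY_{p,j}},\qquad c_0=\PP(\fd=1).$$
Then $\EE\fd^{1/4}<\infty$. The exponents of the primes in $\fd\fn$ are independent. For $p\le N_m^{3/2}$ the exponent has generating function $\exp\sum_{j\ge1}(s^j-1)/(jp^j)=(p-1)/(p-s)$. Hence
\begin{equation}\label{law}
\PP(\fd\fn=n)=\frac{\PP(\fd\fn=1)}n=\frac{c_0}{nv_m}\qquad(P^+(n)\le N_m^{3/2}).
\end{equation}
Define $A'(\cW)=v_m\EE[\fn;\ \fn\in\cA(\cW)]$.

\begin{prop}\label{key}
Suppose that each ratio $N_{j+1}/N_j$ either equals $1$ or tends to infinity. Let $\cW\subset\R^m$ be bounded and Jordan measurable with nonempty interior, and let $\bv z=\bv z(\bN)\to\bv0$. Put
$$\mathcal R=\frac{A'(\cW+\bv z)}{N_1\cdots N_m\Phi}.$$
If \eqref{cond} holds, then $\mathcal R$ tends to a limit in $(0,\infty)$ that depends only on $\omega^*$ and $\cW$. If $\Delta_j\le-\epsilon t_{j-1}$ for some fixed $j$, then $\mathcal R\to0$.
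\end{prop}

\begin{proof}[Deduction of Theorem \ref{main}]
Group together consecutive indices with $\lim N_j/N_{j+1}>0$, and replace each $N_j$ by the largest member of its group. This changes $\alpha$ by $o(1/T)$, and it changes $t_j$, $I$, $u_i$, $\sigma_i^2$ and $\Delta_j$ by $o(1)$. So $\Phi$ changes by a factor $1+o(1)$, and our hypotheses persist with $\epsilon/2$. The window $\cW\in\{\cW_A,\cW_H\}$ is translated by a vector with nonpositive entries, whose limit is determined by $\omega^*$.

By \eqref{tail}, intersecting the window with $[-Z,\infty)^m$ changes $|\cA(\cW)|/(N_1\cdots N_m\Phi)$ by $O(Z^Ce^{-Z})$. We may therefore take $\cW$ bounded. By \eqref{law},
\begin{equation}\label{seed}
|\cA(\cW)|=\sum_{D\ge1}\frac{D\,\PP(\fd=D)}{c_0}A'(\cW_D),\qquad\cW_D=\bigcup_{D_1\cdots D_m=D}\big(\cW-(\log D_j)_{j\le m}\big).
\end{equation}
Also $A'(\cW_D)\le|\cA(\cW_D)|$, since $c_0\PP(\fn=n)\le\PP(\fd\fn=n)$. So, by \eqref{tail}, the terms of \eqref{seed} divided by $N_1\cdots N_m\Phi$ are dominated by a multiple of the summable sequence $\PP(\fd=D)\tau_m(D)(\log3D)^C$. We may thus apply Proposition \ref{key} term by term. Part (b) follows by the compactness of $\mathbb X_k$.

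Under \eqref{cond} we obtain a positive limit $C(\omega^*)$. The possible points $\omega^*$ form a closed set, and a diagonal argument shows that $C$ is continuous on it. Extend $\log C$ continuously to $\mathbb X_k$. If \eqref{asym} were not uniform, it would fail along a sequence with convergent shape, which we have just excluded.
\end{proof}

The rest of the paper, up to Subsection \ref{lastsub}, proves Proposition \ref{key}.

\subsection{A local-to-global estimate}
Let $\cT$ be the set of points in $(0,t_m]$. A \emph{colouring} is a map $\chi:\cT\to\{1,\dots,m\}$ with $\tau\le t_{\chi(\tau)}$ for all $\tau$. So colour $j$ is \emph{available} at the times $s\le t_j$. Let $\cC$ be the set of colourings, and put
$$X(s)=\sum_{\tau\in\cT,\ \tau\le s}\log q(\tau)-\int_0^s(q(u)-1)\,du.$$
Then $|\cC|=e^{X(T)}v_1\cdots v_k$. For $0\le K\le\infty$ define $S^K(\chi)\in\R^m$ by
$$S_j^K(\chi)=\sum_{\chi(\tau)=j,\ \tau\le K}\log p(x_\tau)+\sum_{\chi(\tau)=j,\ \tau>K}x_\tau-v_j.$$
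Call $\chi$ \emph{successful} if $S^\infty(\chi)\in\cW+\bv z$. A point $\tau>t_j$ has $x_\tau>2v_j$, so $\fn\in\cA(\cW+\bv z)$ exactly when some colouring is successful. Put
$$\Psi=v_m\,\EE\Big[\frac{\fn}{N_1\cdots N_m};\ \text{some $\chi$ is successful}\ \Big|\ \cT\Big].$$
Let $\PP_\alpha$ be the law under which $\cT$ has intensity $q(s)^\alpha ds$. Then $\EE_\alpha X(s)=-g(s)$ and $d\PP/d\PP_\alpha=e^{-\alpha X(T)-I}$. Consequently
\begin{equation}\label{tilt}
\mathcal R=\frac\sigma B\,\EE_\alpha\big[e^{-\alpha X(T)}\Psi\big].
\end{equation}

Fix $\eta>0$, sufficiently small in terms of $k$, $\epsilon$ and $\omega^*$. Let $\Omega\ge1$ be the least number such that
\begin{equation}\label{reg}
\Big||\cT\cap(s,s']|-\int_s^{s'}q(u)^\alpha du\Big|\le\Omega+\eta(s'-s)+d(s')^{1/40}
\end{equation}
whenever $0\le s<s'\le t_m$. Summing over unit intervals, we obtain
\begin{equation}\label{sums}
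\sum_{\tau\le s}x_\tau\ll e^s(\Omega+d(s)),\qquad|S^K(\chi)-S^\infty(\chi)|\ll e^{-K}(\Omega+K).
\end{equation}
The last point of colour $j$ is the \emph{leader} of that colour. Call $\chi$ \emph{anchored} if every colour $j$ has a leader exceeding $t_j-\log(C_0\Omega)$. By \eqref{sums} we can fix $C_0$ so that every other colouring has a colour $j$ with $S_j^K(\chi)<-v_j/2$ for all $K$. In particular, successful colourings are anchored.

\begin{lemma}\label{lg}
\textup{(a)} Fix $\cT$ and $\cC'\subset\cC$. Suppose that, for all values of the marks, the set $\{S^0(\chi):\chi\in\cC'\}$ can be covered by $M$ unit cubes. Then
$$\PP(\text{some $\chi\in\cC'$ is successful}\mid\cT)\ll\Omega^CM/(v_1\cdots v_m).$$

\textup{(b)} Let $X^*=\max_{0\le s\le T}\{X(s)-k\log(1+d(s))\}$. Then
$$e^{-\alpha X(T)}\Psi\ll\Omega^Ce^{-c(X^*+|X(T)|)}.$$
\end{lemma}

\begin{proof}
(a) There are $O(\Omega^C)$ choices for the leaders of an anchored colouring. Fix one, and fix the marks of all other points. Success requires $|S^0(\chi)|\ll\Omega$, which confines the vector of the leaders' marks to a set of volume $O(\Omega^mM)$. The density of this vector is $O(\Omega^m/(v_1\cdots v_m))$.

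(b) Fix $s\le T$ and the colours of the points after $s$. For $j\le k$, the remaining points contribute $O(e^{\min\{s,t_j\}}(\Omega+d(s)))$ to $S^0_j$, by \eqref{sums}. The last coordinate is determined by the others. Since $\sum_{j\le k}\min\{s,t_j\}=\int_0^s(q-1)$, part (a) applies to $\cC$ with $M\ll(\Omega+d(s))^k|\cC|e^{-X(s)}$. Hence $\Psi\ll\Omega^Ce^{X(T)-X^*}$. It remains to note that $X^*\ge\max\{0,X(T)\}$ and that $\alpha$ is bounded away from $0$ and $1$.
\end{proof}

\section{Linear constraints on a Poisson process}\label{walk}

Ford \cite[Theorem 1]{F2} proved the following. If $n\ge1$, $u,v>0$ and $w=u+v-n>0$, then the order statistics of $n$ independent uniform points of $[0,1]$ satisfy $\xi_{(i)}\ge(i-u)/v$ for all $i$ with probability
$$1-e^{-2uw/n}+O((u+w)/n).$$
Let $(s,s']$ lie in one of the first $k$ ranges, and condition on its containing $n\ge1$ points. Let $U>0$ and $W=U-X(s')+X(s)>0$. With $u=U/\log q$ and $w=W/\log q$, where $q=q(s')$, Ford's theorem becomes
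\begin{equation}\label{ford}
\PP_\alpha\Big(\max_{[s,s']}X\le X(s)+U\ \Big|\ n\Big)=1-\exp\Big\{-\frac{2UW}{n\log^2q}\Big\}+O\Big(\frac{U+W}n\Big).
\end{equation}
A Poisson variable $Y$ of mean $l$ satisfies $\PP(Y=n)/(n+1)\ll(1+l)^{-3/2}$. Thus, for all real $U$ and $W$,
\begin{equation}\label{ballot}
\PP_\alpha\Big(\max_{[s,s']}X\le X(s)+U,\ \ |U-X(s')+X(s)-W|\le1\Big)\ll\frac{(1+|U|)(1+|W|)}{(1+s'-s)^{3/2}}.
\end{equation}

Let $\cB_L$ be the event that $|X(T)|\le L$ and, in Case II, also that $X(s)\le L+k\log(1+d(s))$ on $[a,T-b]$.

\begin{lemma}\label{walklem}
\textup{(a)} For $L,y\ge1$ we have $\PP_\alpha(\cB_L,\ \Omega\ge y)\ll L^6e^{-cy}B/\sigma$.

\textup{(b)} Fix $L$. On $\cB_L$, outside an event of probability $o_K(1)B/\sigma$, the inequality \eqref{reg} holds with $1$ in place of $\Omega$ for every interval not contained in $\cZ_K$, and
\begin{equation}\label{rep}
X(s)\le-\delta(s)^{1/20}\qquad\text{whenever }\delta(s)\ge K.
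\end{equation}

\textup{(c)} If $L$ is a large constant, then $\PP_\alpha(\cB_L)\gg B/\sigma$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{BL}
\PP_\alpha(\cB_L)\ll L^6B/\sigma.
\end{equation}
In Case I this follows by considering the number of points in a longest one of the first $k$ ranges. In Case II we have $B/\sigma\asymp(1+a)(1+b)T^{-3/2}$. The variables $X(a)$ and $X(T)-X(T-b)$ are independent of each other and of the critical range, and their absolute values have means $O(1+a)$ and $O(1+b)$. Let $s\in[a,T-b]$ and $y\ge1$. Apply \eqref{ballot} on both sides of $s$, and sum over $O(y)$ unit intervals for each of $X(s)$ and $X(T)$. This gives
\begin{equation}\label{touch}
\PP_\alpha\Big(\max_{[a,T-b]}X\le y,\ X(s)\ge-y,\ |X(T)|\le y\Big)\ll\frac{y^6}{(1+d(s))^{3/2}}\cdot\frac B\sigma.
\end{equation}
We use this for $s$ in the grid consisting of $T-b$ and the points of $a+\mathbb Z$ in $[a,T-b]$. Note that $X$ decreases at rate at most $k$. The part of $\cB_L$ on which $\max_{[a,T-b]}X\le L$ is bounded directly by \eqref{ballot}. On the rest, the event in \eqref{touch} occurs at the first grid point $s$ at or after the maximum, with $y=L+k\log(2+d(s))+k$. Summing over $s$ proves \eqref{BL}.

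Next, for an integer $h\ge1$, consider the event that \eqref{reg}, with $y$ in place of $\Omega$, fails for some interval with $h-1<s'-s+d(s')\le h$. Such intervals lie in $\cZ_h$. By Chernoff's bound, after rounding the endpoints, this event has probability $\ll h^2\exp\{-c(y+h^{1/40})\}$.

Suppose that $\cZ_h$ contains $n$ points, and replace them by an independent sample. With probability at least $1/2$ this changes $X$ uniformly by $O(n+h)$. So \eqref{BL} yields
$$\PP_\alpha(\cB_L\mid\cT\cap\cZ_h)\le2\,\PP_\alpha(\cB_{L+C(n+h)})\ll(L+n+h)^6B/\sigma.$$
Now apply the Cauchy--Schwarz inequality and sum over $h$. This proves (a). Summing only over $h>K$ proves the first assertion of (b).

We turn to \eqref{rep} in Case II. Let $h$ be large. By the proof of \eqref{BL}, at a cost of $o_h(1)B/\sigma$ we may assume that $X\le L+k\log(2+h)$ on $[a,T-b]$. Apply \eqref{touch} with $y=d(s)^{1/15}+k+1$, and sum over the grid points with $d(s)\ge h-1$. Since $6/15-3/2<-1$, we may assume at the same cost that $X(s)\le-d(s)^{1/15}$ for all $s\in[a,T-b]$ with $d(s)\ge h$. By (a) we may also assume that $\Omega\le h$. If $s\le2a$ or $s\ge T-2b$, then $g(s)\gg\delta(s)$, so \eqref{reg} gives $X(s)\le O(h)-c\delta(s)$. Every other $s$ has $d(s)\ge\delta(s)/2$. Thus \eqref{rep} holds once $K$ is large in terms of $h$.

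In Case I we have $g(s)\gg(a(T-s)+bs)/T$ on $[a,T-b]$, as one checks at the endpoints. Hence
$$g(s)\gg g_0(s):=\min\{s,\ a+bs/T\}\ge\sqrt s\qquad(1\le s\le T/2).$$
Apply Kolmogorov's inequality to the martingale $X+g$ on dyadic blocks. The probability that $X(s)>-g(s)/2$ for some $s\in[K,T/2]$ is then
$$\ll\sum_{i\ge0}\frac{2^iK}{g_0(2^iK)^2}\ll\frac1K+\frac T{ab}.$$
Given the points up to $T/2$, the event $\cB_L$ has probability $O(L/\sigma)$. Reversing time, we treat $[T/2,T-K]$ in the same way. This proves (b).

In Case I, part (c) follows from the local limit theorem for the Poisson distribution. In Case II, with probability at least $1/2$, the variables $X(a)$ and $X(T)-X(T-b)$ lie within $C\sqrt a$ and $C\sqrt b$ of their means. Given them, the number of points in the critical range makes $|X(T)|\le\log m$ with probability $\gg1/\sigma$. Now use \eqref{ford} with $U=L-X(a)\asymp L+a$ and $W=L-X(T-b)\asymp L+b$. Its main term is $\gg B$, and it dominates the error term when $L$ is large.
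\end{proof}

Let $\cE_L$ be the event that $|X(T)|\le L$, $\Omega\le L$ and
\begin{equation}\label{EL}
X(s)\le L-s^{1/20},\qquad X(T-s)-X(T)\le L-s^{1/20}\qquad(0\le s\le T/2).
\end{equation}

\begin{cor}\label{tight}
We have $\mathcal R\ll1$ and
$$\mathcal R=\frac\sigma B\EE_\alpha\big[e^{-\alpha X(T)}\Psi;\ \cE_L\big]+o_L(1).$$
Moreover, $\PP_\alpha(\cE_L)\asymp_LB/\sigma$ when $L$ is large.
\end{cor}

\begin{proof}
By Lemmas \ref{lg}(b) and \ref{walklem}(a), the right side of \eqref{tilt} is bounded, and the complement of $\cB_h\cap\{\Omega\le h\}$ contributes $o_h(1)$ to it. On this event the integrand is $O_h(1)$, and $X(s)=O_{h,K}(1)$ when $\delta(s)\le K$. By Lemma \ref{walklem}(b), the part of the event outside $\cE_L$ therefore has probability $o_L(1)B/\sigma$ for fixed $h$. This proves the formula. The last claim follows by using Lemma \ref{walklem}(c) as well, and the inclusion $\cE_L\subset\cB_{2L}$.
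\end{proof}

Let $\mathbb G$ be the closed subgroup of $\R$ generated by the numbers $\log q_i$ of the long ranges. We integrate over its cosets with respect to Lebesgue measure if $\mathbb G=\R$, and with respect to $l$ times counting measure if $\mathbb G=l\mathbb Z$. If $K$ exceeds all the bounded $\ell_i$, then $X(T)$ lies in the coset
$$\mathbb G_K=\sum_{\tau\in\cT\cap\cZ_K}\log q(\tau)-(t_1+\dots+t_k)+\mathbb G.$$
Since $\log m\in\mathbb G$, only the residue of $t_1+\dots+t_k$ modulo $\log m$ matters here.

\begin{lemma}\label{llt}
Fix such a $K$, and let $F$ be a Lipschitz function on $[-L,L]$, extended by zero. Then
$$\sigma\,\EE_\alpha[F(X(T))\mid\cT\cap\cZ_K]=\frac1{\sqrt{2\pi}}\int_{\mathbb G_K}F(x)\,dx+o(1),$$
uniformly when $|\cT\cap\cZ_K|$ and the Lipschitz norm of $F$ are bounded.
\end{lemma}

\begin{proof}
Up to a constant, $X(T)$ equals $\sum n_i\log q_i$, summed over the long ranges with $i\le k$, where the $n_i$ are independent Poisson variables. Its mean is $O(1)$ and its variance is $\sigma^2+O(1)$. Apply the local limit theorem to the count $n_h$ of a longest such range. We obtain a Gaussian factor in the sum of the other terms, multiplied by the periodization of $F$ modulo $\log q_h$.

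A bounded shift of any other $n_i$ changes its law by $o(1)$ in total variation, and changes the Gaussian factor by $o(1)$. So we may average the periodization over such shifts, which equidistribute in $\mathbb G/(\log q_h)\mathbb Z$. The central limit theorem then evaluates the mean of the Gaussian factor.
\end{proof}

\section{The first two moments}\label{pairs}

In this section and the next we fix $\cT\in\cE_L$, so that $|\cC|\asymp v_1\cdots v_k$. All estimates are uniform in $\cT$, and implied constants may depend on $L$.

\subsection{Good colourings}
Call $\chi$ \emph{balanced} if, for every interval $(s,s']$ inside a range and every colour $j$ available there,
$$\Big||\chi^{-1}(j)\cap(s,s']|-\frac{|\cT\cap(s,s']|}{q(s')}\Big|\le G+\eta(s'-s)+d(s')^{1/40}.$$
The intervals with $h-1<s'-s+d(s')\le h$ cut out $O(h^2)$ subsets of $\cT$. Each of these has at most a constant times as many points as the right side above. By Hoeffding's inequality, the proportion of unbalanced colourings is therefore
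$$\ll\sum_{h\ge1}h^2e^{-c(G+h^{1/40})}=o_G(1).$$
Call $\chi$ \emph{good} if it is anchored and balanced.

Write $S=S^K$. The sum $z$ of the coordinates of $S(\chi)$ does not depend on $\chi$. Fix a bounded interval $\mathcal I$ containing every number within distance $1$ of the coordinate sum of a point of $\cW$. For a function $F$ of the marks put
$$\MM[F]=v_m\,\EE[F;\ z\in\mathcal I\mid\cT].$$
The measure $\MM$ has mass $O(1)$, even if we condition on all marks but that of the last point. Indeed, either the last point exceeds $t_m-\log(C_0L)$, in which case its mark has density $O(1/v_m)$, or else $z\notin\mathcal I$.

Let $\cC'$ be a set of anchored colourings and let $F\ge0$. Integrating over the marks of the leaders gives
\begin{equation}\label{first}
\MM\Big[\sum_{\chi\in\cC'}F(S(\chi))\Big]\ll\frac{|\cC'|}{|\cC|}\int_{w_1+\dots+w_m\in\mathcal I}F(\bv w)\,d\bv w.
\end{equation}
The constant here does not depend on $G$. The constants in the second moment estimates below may depend on it.

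\subsection{A convexity inequality}
From here until Subsection \ref{optimal} we assume \eqref{cond}. A \emph{profile} is a nonincreasing function $r:(0,T]\to\mathbb N$ with $r(s)\le q(s)$. For a profile put
$$s^*=\meas\{r\ge2\},\qquad P=\meas\{1<r<q\},\qquad E(r)=\int_0^Tf(q(s),r(s))\,ds.$$

\begin{lemma}\label{convex}
There is $c=c(k,\epsilon,\omega^*)>0$ such that every profile satisfies
$$E(r)\le-g(s^*)-cP\qquad\text{or}\qquad E(r)\le-cs^*.$$
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{EP}
E(r)\le-c_1P
\end{equation}
for a small constant $c_1>0$. Put $\tilde f(q,r)=f(q,r)+c_1(r-1)(q-r)$. It suffices to prove that $\int_0^T\tilde f(q,r)\le0$. Describe $r$ by the numbers $s_j=\meas\{r\ge q_j\}$, which range over the polytope $0\le s_1\le\dots\le s_k$, $s_j\le t_j$. Then
$$\int_0^T\tilde f(q,r)=\sum_{j=1}^k\int_0^{s_j}\big(\tilde f(q(s),q_j)-\tilde f(q(s),q_j-1)\big)\,ds.$$
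As $q^{\alpha-1}$ is strictly decreasing in $q$, each integrand is nondecreasing in $s$ when $c_1$ is small. So the right side is convex, and we may assume that $(s_j)$ is a vertex.

At a vertex, each maximal block $s_i=\dots=s_{j-1}$ of equal coordinates has the value $0$ or $t_i$. Thus $\{r<q\}$ is a disjoint union of intervals $(s,t_{j-1}]$ on which $r=q_j$, where $2\le j\le m$. Since $\int_0^Tf(q,q)=0$, it is enough to show that
$$\int_s^{t_{j-1}}\big(f(q,q)-\tilde f(q,q_j)\big)\ge0.$$
For $j=m$ the integral is $g(s)\ge0$. For $j\le k$ we apply the sign rule to the limit of $\alpha$. It shows that $f(q,q)-f(q,q_j)$ is at most $o(1)$ up to some time, and is $\gg1$ from then until $t_{j-1}$. If $s$ lies after that time, the integral of this difference over $(s,t_{j-1}]$ is $\gg t_{j-1}-s$. Otherwise it is at least $\Delta_j-o(t_{j-1})\gg t_{j-1}$. Taking $c_1$ small, we obtain \eqref{EP}.

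Now suppose that $r(s_0)=q(s_0)$ for some $s_0\in(a,T]$. Apply \eqref{EP} to the profile that equals $r$ up to $s_0$ and $q$ afterwards. This gives
$$\int_0^{s_0}\big(f(q,q)-f(q,r)\big)\ge c_1\meas\{s\le s_0:r<q\}.$$
After time $a$ we have $f(q,q)\ge-o(1)$. Since $f(q,1)=0$ and $f$ is strictly convex in $r$, it follows that $f(q,q)-f(q,r)\gg1$ there whenever $1<r<q$. Hence $E(r)+g(s^*)=-\int_0^{s^*}(f(q,q)-f(q,r))\le-cP$.

If there is no such $s_0$, then $f(q,q)\le-c$ wherever $r=q$. So $E(r)\le-c(s^*-P)+CP$. Combining this with \eqref{EP} gives the second alternative.
\end{proof}

\subsection{Combinatorial arguments}
Let $\chi$ and $\chi'$ be good. We regard each $\tau\in\cT$ as an edge joining the vertex $\chi(\tau)$ in a left copy of $\{1,\dots,m\}$ to the vertex $\chi'(\tau)$ in a right copy. Let $\Gamma_s$ be the bipartite graph formed by the edges $\tau\ge s$.

Call $\tau$ a \emph{pivot} if its endpoints are not connected by the later edges. The pivots form a forest, and those with $\tau\ge s$ span the components of $\Gamma_s$. The $m$ leaders of $\chi$ are pivots; we call the other pivots \emph{jumps}. Let $r(s)-1$ be the number of jumps $\tau\ge s$. If the nontrivial components of $\Gamma_s$ have left parts $U_\iota$ and right parts $U'_\iota$, then counting the edges of the forest gives
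\begin{equation}\label{rank}
r(s)-1=\sum_\iota(|U'_\iota|-1).
\end{equation}
So no jump exceeds $T$, the function $r$ is a profile, and $s^*$ is the last jump, or $0$ if there is none. Define the weight
$$w(\chi,\chi')=\prod_{\tau\text{ a jump}}e^{-\tau}=\exp\Big\{-\int_0^T(r-1)\Big\}.$$
We call the pair \emph{$J$-near} if $s^*\le J$, and \emph{$J$-far} if $\meas\{s\le T:r<q\}=P+T-s^*\le J$.

\begin{lemma}\label{pairsum}
Fix a good $\chi$, and let $\chi'$ range over the good colourings.

\textup{(a)} We have $\sum_{\chi'}w(\chi,\chi')\ll1$. The pairs that are neither $J$-near nor $J$-far contribute $o_J(1)$ to this sum.

\textup{(b)} There are $O_J(1)$ pairs that are $J$-near. For each of them there is a permutation $\pi$ such that $\chi'(\tau)=\pi(\chi(\tau))$ for all $\tau>J$.

\textup{(c)} A $J$-far pair has $w(\chi,\chi')\ll_J1/|\cC|$. For each $j\le k$, the left and right copies of $j$ and $m$ all lie in one component of $\Gamma_{t_j-J-C}$.
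\end{lemma}

\begin{proof}
(a) Fix the jumps and the values of $\chi'$ at the pivots. This determines the components of every $\Gamma_s$. At any other point $\tau$, the colour $\chi'(\tau)$ must lie in the right part of the component of $\chi(\tau)$ in $\Gamma_\tau$. By \eqref{rank} there is only one choice when $\tau>s^*$.

Cut $(0,s^*]$ at the pivots and at the $t_i$, obtaining $O(1)$ intervals $(s,s']$. For each of them we bound the logarithm of the number of choices minus $\int_s^{s'}(r-1)$. If $r=q$, this is at most $X(s')-X(s)$.

Suppose that $1<r<q$ and that no available vertex is isolated. Then the $U_\iota$ and the $U'_\iota$ are two partitions of a set of size $q$, and $\sum(|U_\iota|-1)=r-1$. By Gibbs' inequality and the superadditivity of $(1+y)\log(1+y)$,
$$\sum_\iota|U_\iota|\log|U'_\iota|\le\sum_\iota|U_\iota|\log|U_\iota|\le r\log r.$$
Since $\chi$ is balanced and $\Omega\le L$, our quantity is at most
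$$(s'-s)f(q,r)+O(1+d(s')^{1/40})+C_k\eta(s'-s),$$
where $C_k$ depends only on $k$. If some available vertex $j$ is isolated, then the interval lies within $O(1)$ of $t_j$, because both colourings are anchored, and the same bound is trivial. In either case $X(s')-X(s)$ equals $(s'-s)f(q,q)$ up to errors of the same kind.

Within the $i$-th range, the set $\{1<r<q\}$ is an interval ending at $\min\{t_i,s^*\}$. So the endpoints just considered satisfy $d(s')\le P+\delta(s^*)$. Adding up, we find that the logarithm of the total weight of our colourings $\chi'$ is at most
$$X(s^*)+g(s^*)+E(r)+O(1+\delta(s^*)^{1/40})+C_k\eta P.$$
In the first alternative of Lemma \ref{convex} we use $X(s^*)\le2L-\delta(s^*)^{1/20}$. In the second we use $X(s^*)+g(s^*)\le O(1)+C_k\eta s^*$, which follows from \eqref{reg}. In both cases the total weight is
$$\ll\exp\{-cP-c\,\delta(s^*)^{1/20}\}.$$

Every jump lies within distance $P$ of $s^*$ or of some $t_i$. So, when $P+\delta(s^*)\le h$, all the jumps lie in $\cZ_h$, and there are $O(h^k)$ ways to choose them. Summing over $h$ proves (a), because a pair that is neither near nor far has $P+\delta(s^*)>J$.

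(b) The edges $\tau>J$ meet all $2m$ vertices. By \eqref{rank}, each component that they form has one right vertex. So there are $m$ components, and each is a matched pair of vertices. There are $O_J(1)$ points $\tau\le J$.

(c) The first claim holds because $\int_0^T(q-1)=\log(v_1\cdots v_k)$. The times $s$ at which an available vertex is isolated have measure $O(1)$. So some $s\in(t_j-J-C,t_j]$ has $r(s)=q(s)$ and no such vertex. By \eqref{rank}, all available vertices are then connected in $\Gamma_s$.
\end{proof}

For $\bv R\in[1,\infty)^k$ put $\cK_{\bv R}(\bv w)=\prod_{j\le k}R_j^{-1}e^{-|w_j|/R_j}$. We write $\cK_R$ when all $R_j$ equal $R$.

\begin{lemma}\label{second}
For good $\chi$ and $\chi'$ we have
\begin{equation}\label{pairbound}
\MM\big[\cK_{\bv R}(S(\chi))\,\cK_{\bv R'}(S(\chi'))\big]\ll w(\chi,\chi')/|\cC|.
\end{equation}
If all entries of $\bv R'$ are at least $R$, then the sum of the left side over the good pairs that are not $J$-far is $o_J(1)+O_J(1/R)$.
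\end{lemma}

\begin{proof}
By \eqref{sums} we may replace $S$ by $S^0$, after enlarging $\mathcal I$. Fix the marks of the points that are not pivots. Root each tree of the forest at a right vertex, with the right copy of $m$ among the roots. The coordinates of $S^0(\chi)$ and $S^0(\chi')$ at the non-root vertices are obtained from the marks of the pivots by a triangular affine map with unit diagonal. Their joint density is therefore
$$\ll\prod_{\tau\text{ a pivot}}e^{-\tau}\ll\frac{w(\chi,\chi')}{v_1\cdots v_m}.$$
Integrate over these coordinates, and bound the factors of $\cK_{\bv R'}$ at the roots by $1$. This gives \eqref{pairbound}.

For the last claim, use Lemma \ref{pairsum}(a) for the pairs that are not near. For the near pairs use Lemma \ref{pairsum}(b), the bound $\cK_{\bv R'}\le1/R$, and \eqref{first}.
\end{proof}

\section{The Poisson approximation}\label{poisson}

Let $\fS$ be the group of permutations of the coordinates that fix $\bN$, and let $\fS\cW$ be the union of the images of $\cW$ under $\fS$. Let $\nu_K=|\cT\cap(0,K]|$ and $\fn_K=\prod_{0<\tau\le K}p(x_\tau)$. Fix a Lipschitz probability density $\psi$ on $\R$ supported on $[-1,0]$, and define
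\begin{align*}
\Lambda_K(z)&=\frac{\lambda_{\fS\cW}(\fn_K,z)}{|\fS|\,m^{\nu_K}},\\
\rho_K&=\frac1{|\cC|}\sum_{\chi\in\cC}\prod_{j=1}^kK\psi\Big(\frac K{v_j}\Big(\sum_{\chi(\tau)=j,\ \tau>t_j-K}x_\tau-v_j\Big)\Big),\\
\Theta_K&=K^{k+2}\psi\Big(\frac{K^{k+2}}{v_m}\Big(\sum_{t_m-K<\tau\le t_m}x_\tau-\sum_{j=1}^mv_j\Big)\Big),\\
\Psi_K(x)&=\EE\Big[\Theta_K\int_\R e^z\big(1-\exp\{-e^x\Lambda_K(z)\rho_K\}\big)\,dz\ \Big|\ \cT\Big].
\end{align*}
The function $\Lambda_K$ is bounded and supported on $\mathcal I$. Note that $\Psi_K$ depends only on $\cT\cap\cZ_K$.

\begin{prop}\label{PA}
Uniformly for $\cT\in\cE_L$ we have $\Psi=\Psi_K(X(T))+o_K(1)$.
\end{prop}

\begin{proof}
We may assume that the last point exceeds $t_m-\log(C_0L)$, since otherwise $\Psi=\Psi_K=0$. We write $\approx$ for equality up to an error $o_G(1)+o_J(1)+o_R(1)+o_K(1)$. Neither $\Psi$ nor $\Psi_K$ depends on $G$, $J$ or $R$, so it suffices to show that $\Psi\approx\Psi_K(X(T))$.

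\medskip
\emph{Step 1: restriction to good colourings.}
By \eqref{first} we may discard the unbalanced colourings. We may also discard the event that some anchored $\chi$ has $S(\chi)$ within $|\bv z|+O(Ke^{-K})$ of the boundary of $\cW$. So \eqref{sums} gives
\begin{equation}\label{step1}
\Psi\approx\MM\big[e^z;\ S(\chi)\in\cW\text{ for some good }\chi\big].
\end{equation}
The group $\fS$ permutes the good colourings, so we now replace $\cW$ by $\fS\cW$.

Write $\chi=(\kappa,\zeta)$, where $\kappa$ colours the points $\tau\le K$ and $\zeta$ colours the others. Accordingly $S(\chi)=S(\kappa)+S(\zeta)$, with the terms $-v_j$ included in $S(\zeta)$. Put
$$\mathcal L_\zeta=\bigcup_{\kappa:\ (\kappa,\zeta)\text{ good}}(\cW-S(\kappa)).$$
The event in \eqref{step1} says that $S(\zeta)\in\mathcal L_\zeta$ for some $\zeta$.

Let $Y$ be a centred Gaussian vector with covariances $R^2(1_{i=j}/m-1/m^2)$. Its coordinates sum to zero, and its first $k$ coordinates have a density. Regarding the marks as fixed, put $p_\zeta=\PP(S(\zeta)+Y\in\mathcal L_\zeta)$. Then
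\begin{equation}\label{pz}
p_\zeta\ll\sum_{\kappa:\ (\kappa,\zeta)\text{ good}}\cK_R(S(\kappa,\zeta)).
\end{equation}
Two colourings with the same $\zeta$ have $s^*\le K$, so they are not $J$-far. Hence $\MM[\sum_\zeta p_\zeta^2]\approx0$, by Lemma \ref{second}.

\medskip
\emph{Step 2: a Gaussian perturbation.}
We claim that
\begin{equation}\label{step2}
\Psi\approx\MM\Big[e^z\Big(1-\exp\Big\{-\frac1{|\fS|}\sum_\zeta p_\zeta\Big\}\Big)\Big].
\end{equation}
Let $\cT_0=\cT\cap(t_1/3,2t_1/3]$ and $n_0=|\cT_0|\asymp t_1$. Take independent standard Gaussians $Z_\tau$ for $\tau\in\cT_0$, with average $\bar Z$, and add $R(Z_\tau-\bar Z)/\sqrt{n_0}$ to $x_\tau$. The law of these marks changes by $O(n_0Re^{-t_1/3})=o(1)$ in total variation. Given them, $\MM$ has bounded mass, so the right side of \eqref{step1} changes by $o(1)$.

The perturbation preserves $z$ and adds a Gaussian vector $Y_\zeta$ to $S(\zeta)$. Let $\pi_{ij}$ be the proportion of $\tau\in\cT_0$ with $\zeta(\tau)=i$ and $\zeta'(\tau)=j$, and let $\pi_i$ and $\pi_j'$ be the marginals. Then
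\begin{equation}\label{cov}
\operatorname{Cov}(Y_{\zeta,i},Y_{\zeta',j})=R^2(\pi_{ij}-\pi_i\pi'_j).
\end{equation}

Call a good $\chi=(\kappa,\zeta)$ a \emph{candidate} if $|S(\chi)|\le R^2$ before the perturbation, and in that case call $\zeta$ a candidate too. By \eqref{first} and Chebyshev's inequality for $Y_\zeta$ and $Y$, the other $\zeta$ contribute $O(R^{-2})$ both to the perturbed version of \eqref{step1} and to $\MM[\sum p_\zeta]$. Outside a set of $\MM$-measure $\approx0$, the candidates have the following properties.
\begin{enumerate}
\item There are at most $R^{2k+1}$ of them. This follows from \eqref{first}.
\item Each has $|\pi_i-1/m|\le n_0^{-1/3}$ for all $i$. Only $o(|\cC|)$ colourings violate this inequality, so \eqref{first} applies.
\item Each pair of them is $K$-near or $K$-far. This follows from \eqref{pairbound} and Lemma \ref{pairsum}(a), since $1_{|\bv w|\le R^2}\ll_R\cK_1(\bv w)$.
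\item Each $K$-far pair has $|\pi_{ij}-1/m^2|\le n_0^{-1/3}$ for all $i,j$. Only $o(|\cC|^2)$ pairs violate this inequality, so \eqref{pairbound} and Lemma \ref{pairsum}(c) apply.
\end{enumerate}

If two candidates are $K$-near, then $\zeta'=\pi\circ\zeta$ by Lemma \ref{pairsum}(b), and $v_j-v_{\pi(j)}=O_{K,R}(1)$ for all $j$. Our hypothesis on the ratios $N_{j+1}/N_j$ then forces $\pi\in\fS$. The group $\fS$ acts freely on the candidates $\zeta$. Both $p_\zeta$ and the event $S(\zeta)+Y_\zeta\in\mathcal L_\zeta$ are constant on its orbits.

Choose one candidate from each orbit. By (1)--(4) and \eqref{cov}, the corresponding vectors $Y_\zeta$ are bounded in number, and their joint covariance matrix is within $o(1)$ of that of independent copies of $Y$. The latter is nondegenerate in the first $k$ coordinates of each copy. So the two joint laws differ by $o(1)$ in total variation. The probability that no candidate lands in its set $\mathcal L_\zeta$ is therefore $\prod(1-p_\zeta)+o(1)$, the product being over the representatives. Since $|\prod(1-p_\zeta)-\exp\{-\sum p_\zeta\}|\le\sum p_\zeta^2$, we obtain \eqref{step2}.

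\medskip
\emph{Step 3: a law of large numbers.}
Fix $z$ and the marks of the points $\tau\le K$, and regard $p_\zeta$ as a function of the first $k$ coordinates of $S(\zeta)$. Its integral $\lambda_\zeta$ is the volume of the section of $\mathcal L_\zeta$ by the hyperplane with coordinate sum $z-\log\fn_K$. Put
$$\psi_\zeta=\prod_{j=1}^k\frac K{v_j}\psi\Big(\frac{KS_j(\zeta)}{v_j}\Big),\qquad F_\zeta=p_\zeta-\lambda_\zeta\psi_\zeta.$$
Thus $F_\zeta$ has integral zero. We claim that $\MM[(\sum_\zeta F_\zeta)^2]\approx0$.

With $\bv R=(v_j/K)_{j\le k}$, it follows from \eqref{pz} that
\begin{equation}\label{Fz}
|F_\zeta|\ll\sum_{\kappa:\ (\kappa,\zeta)\text{ good}}(\cK_R+\cK_{\bv R})(S(\kappa,\zeta)).
\end{equation}
By Lemma \ref{second}, we need only consider the pairs $(\zeta,\zeta')$ that extend to a $J$-far pair of good colourings. For such a pair, Lemma \ref{pairsum}(c) shows that the pivots form a spanning tree and that they all exceed $K$. Fix the other marks. Let $\bv w$ and $\bv w'$ be the first $k$ coordinates of $S(\zeta)$ and $S(\zeta')$. The joint density of $(z,\bv w,\bv w')$ is
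$$\mathcal P(z,\bv w,\bv w')=\prod_{\tau\text{ a pivot}}e^{-\tau}\varphi(e^{-\tau}x_\tau).$$
Changing $w_j$ by $y$ changes the marks by $\pm y$ along the path in the tree from the left vertex $j$ to the left vertex $m$, and changes no other mark. By Lemma \ref{pairsum}(c), every edge of this path has $\tau\ge t_j-J-C$. Therefore
$$|\mathcal P(z,\bv w,\bv w')-\mathcal P(z,\bv0,\bv w')|\ll_J\frac1{v_m|\cC|^2}\sum_{j\le k}\frac{|w_j|}{v_j}.$$
The term $\mathcal P(z,\bv0,\bv w')$ contributes nothing, because $F_\zeta$ has integral zero. Using \eqref{Fz}, we get
$$|\MM[F_\zeta F_{\zeta'}]|\ll_J\frac{m^{2\nu_K}}{|\cC|^2}\Big(\frac R{v_1}+\frac1K\Big).$$
There are $|\cC|m^{-\nu_K}$ choices of $\zeta$, so the claim follows.

We may thus replace $p_\zeta$ by $\lambda_\zeta\psi_\zeta$ in \eqref{step2}. Next,
$$0\le\lambda_\cW(\fn_K,z)-\lambda_\zeta\ll|\{\kappa:(\kappa,\zeta)\text{ is not good}\}|.$$
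If $\psi_\zeta\ne0$ and $z\in\mathcal I$, then $(\kappa,\zeta)$ is anchored. So \eqref{first} allows us to replace $\lambda_\zeta$ by $\lambda_\cW(\fn_K,z)$, at a cost of $o_G(1)$. Finally, by \eqref{sums},
$$m^{\nu_K}\sum_\zeta\psi_\zeta=e^{X(T)}\rho_K+O(K^{k+2}e^{-K}).$$
We conclude that
$$\Psi\approx\MM[h(z,\rho_K)],\qquad\text{where}\quad h(z,\rho)=e^z\big(1-\exp\{-e^{X(T)}\Lambda_K(z)\rho\}\big).$$

\medskip
\emph{Step 4: smoothing the total.}
Fix all marks except the mark $x$ of the last point. The density $\varphi^*$ of $x$ is $O(1/v_m)$ and has Lipschitz constant $O(1/v_m^2)$. A colour $j$ is available at this point only if $v_j\asymp v_m$, so $\rho_K$ has Lipschitz constant $O(K^{k+1}/v_m)$ as a function of $x$. Let $x_0$ be the value of $x$ for which $z=0$.

In $\MM[h(z,\rho_K)]$ the variable $x$ ranges over $x_0+\mathcal I$. In $\Psi_K(X(T))$ it is integrated against $\Theta_K$, which has integral $v_m$ and is supported within $O(v_mK^{-k-2})$ of $x_0$. The function $h$ is bounded, and Lipschitz in $\rho$. So both conditional expectations equal
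$$v_m\varphi^*(x_0)\int_\R h(z,\rho_K(x_0))\,dz+O(1/K).$$
This completes the proof.
\end{proof}

\section{Completion of the proofs}\label{completion}

\subsection{Existence of the limit}
By Corollary \ref{tight} and Proposition \ref{PA},
\begin{equation}\label{R1}
\mathcal R=\frac\sigma B\,\EE_\alpha\big[e^{-\alpha X(T)}\Psi_K(X(T));\ \cE_L\big]+o_L(1)+o_K(1).
\end{equation}
We now separate the conditions in $\cE_L$ that concern $\cZ_K$ from the others. Let $K$ be a large integer, and let $\cZ'$ be the union of the components of $\cZ_K$ that contain $0$ and $T$. Let $\cE_{L,K}$ be the event that \eqref{reg} holds with $L$ in place of $\Omega$ for the intervals contained in $\cZ_K$, and that the two inequalities in \eqref{EL} hold when $s\in\cZ'$ and when $T-s\in\cZ'$, respectively. This event depends only on $\cT\cap\cZ_K$. Integrating over the mark of the last point shows that $\Psi_K\ll_L1$ on it. In Case II let $\mathcal F$ be the event that $X\le0$ on $[a,T-b]\setminus\cZ'$. In Case I let $\mathcal F$ be the sure event. Then
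$$\cE_L\subset\cE_{L,K}\cap\mathcal F\cap\{|X(T)|\le L\}\subset\cB_{2L}.$$
By Lemma \ref{walklem}(b), we may replace $\cE_L$ in \eqref{R1} by the middle event.

Condition on $\cT\cap\cZ_K$ satisfying $\cE_{L,K}$, and put
$$U^\sharp=\begin{cases}1&\text{if }a\to\infty,\\-X(K)&\text{if }a=0,\end{cases}\qquad W^\sharp=\begin{cases}1&\text{if }b\to\infty,\\\dfrac{X(T)-X(T-b-K)}{1+g(T-b)}&\text{if }b=O(1).\end{cases}$$
Which line applies is determined by $\omega^*$, and both quantities depend only on $\cT\cap\cZ_K$. We claim that $1_{\mathcal F}$ may be replaced by $(1+o_K(1))B^*U^\sharp W^\sharp$. In Case I this follows from Lemma \ref{B}.

In Case II, put $U=-X(a+K)$ and $W_0=X(T)-X(T-b-K)$. If $a\to\infty$, then $U/g(a)\to1$ in $L^2$, and otherwise $U\ge K^{1/20}-L$. The same holds for $W_0$, with $b$ and $g(T-b)$ in place of $a$ and $g(a)$. So, outside an event of probability $o(1)$ that is independent of the points in $[a+K,T-b-K]$,
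$$U\sim(1+g(a))U^\sharp,\qquad W_0\sim(1+g(T-b))W^\sharp.$$
The exceptional event contributes $o(1)$ to \eqref{R1}. Before the replacement this follows from \eqref{ballot} and the convergence in $L^2$. After the replacement it holds because $|X(T)|\le L$ has conditional probability $O(1/\sigma)$.

Outside the exceptional event, $\mathcal F$ says just that $X\le0$ on $[a+K,T-b-K]$. If $|X(T)|\le L$, then the increment of $X$ over this interval is $o(T)$. Since the range is critical, the number $n$ of points in the interval then satisfies $n\log^2q\sim\sigma^2$. Apply \eqref{ford} with $W=W_0-X(T)$. Its error term is $o_K(1)$ times its main term, so the conditional probability of $\mathcal F$ is
$$(1+o_K(1))\big(1-e^{-2UW_0/\sigma^2}\big).$$
If $a,b\to\infty$, this is $(1+o_K(1))B^*$. Otherwise $UW_0=o(T)$, and we linearize both this expression and $B^*$. The claim follows.

Lemma \ref{llt} now gives $\mathcal R=C_{L,K}+o_L(1)+o_K(1)$, where
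\begin{equation}\label{CLK}
C_{L,K}=\frac{c^*}{\sqrt{2\pi}}\lim_{\bN}\EE_\alpha\Big[U^\sharp W^\sharp\int_{\mathbb G_K\cap[-L,L]}e^{-\alpha x}\Psi_K(x)\,dx;\ \cE_{L,K}\Big],
\end{equation}
provided that this limit exists. To see that it does, translate each component of $\cZ_K$ to the origin. The intensities then converge in $L^1$, and so do the positions of the $t_j$, the ratio $(v_1+\dots+v_m)/v_m$, and $t_1+\dots+t_k$ modulo $\log m$ in the ordinary sense. All these limits, and the groups $\mathbb G$ and $\fS$, are determined by $\omega^*$. The integrand is bounded for fixed $L$ and $K$. It converges almost surely under the natural coupling, as long as $L$ avoids a countable set arising from the sharp cut-offs. We restrict $L$ accordingly.

Thus $C_{L,K}$ depends on the sequence only through $\omega^*$. In particular, it is the same in Cases I and II. Every limit point of $\mathcal R$, along any sequence satisfying our hypotheses with this $\omega^*$, lies within $o_L(1)+o_K(1)$ of $C_{L,K}$. So all these limit points coincide. They are finite by Corollary \ref{tight}.

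\subsection{Positivity of the limit}
Fix $L$ with $\PP_\alpha(\cE_L)\gg B/\sigma$, and let $h$ be large in terms of $L$. Given $\cT\in\cE_L$, delete its points in $\bigcup_{j\le m}(t_j-h,t_j]$, and insert $m$ points $\tau_j$ with $|\tau_j-t_j+\log(5/2)|\le1/100$. By the independence of disjoint parts of a Poisson process, the configurations so obtained have probability $\gg B/\sigma$. They lie in $\cE_{L'}$ for a constant $L'$.

Fix such a configuration. A positive proportion of its colourings satisfy $\chi(\tau_j)=j$ for all $j$, and at least half of these are good when $G$ is large. By \eqref{sums}, the other points contribute at most $v_j/100$ to $S^\infty_j(\chi)$. Since $\cW$ has nonempty interior and $\varphi>0$ on $(2,3)$, each such colouring is successful with probability $\gg1/(v_1\cdots v_m)$.

So the number $Z$ of successful good colourings satisfies $\MM[Z]\gg1$. By \eqref{pairbound} and Lemma \ref{pairsum}(a), $\MM[Z^2]\ll1$. The Cauchy--Schwarz inequality gives $\Psi\gg1$, and \eqref{tilt} gives $\mathcal R\gg1$. This proves the first assertion of Proposition \ref{key}.

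\subsection{Optimality of condition \eqref{cond}}\label{optimal}
Assume now that $\Delta_j\le-\epsilon t_{j-1}$. Corollary \ref{tight} and \eqref{first} did not use \eqref{cond}. By these and Lemma \ref{lg}(a), it suffices to cover the vectors $S^0(\chi)$ of the balanced colourings by $o(|\cC|)$ unit cubes, for $\cT\in\cE_L$.

Call two colourings equivalent if they give the colours $1,\dots,j-1$ to the same points. By \eqref{sums}, one class is covered by $O(v_j\cdots v_k)$ cubes. The class of $\chi$ has
$$M=\prod_{\tau:\ \chi(\tau)\ge j}\min\{q(\tau),q_j\}$$
elements. If $\chi$ is balanced, then
\begin{align*}
\log\frac M{v_j\cdots v_k}&\ge\sum_{i<j}\ell_if(q_i,q_j)+X(T)-X(t_{j-1})-C_k\eta t_{j-1}-O(1)\\
&\ge-\Delta_j-C'_k\eta t_{j-1}-O(1),
\end{align*}
which tends to infinity. The classes are disjoint, so those containing a balanced colouring are covered by $o(|\cC|)$ cubes in all. This completes the proof of Proposition \ref{key}, and with it that of Theorem \ref{main}.

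\subsection{Proof of Theorem \ref{explicit}}\label{lastsub}
We again work along a sequence with convergent shape. Now all ranges are long and $\mu_1^*<0<\mu_k^*$. So we are in Case I, the group $\fS$ is trivial, and $B\to1/c^*$. Also $\mathbb G=\R$, because $\log2/\log3$ is irrational. Under $\PP_\alpha$, the variables $\Lambda_K$ and $\Theta_K$ and the $k$ factors $\rho_{K,j}$ into which $\rho_K$ splits are independent, since they depend on different components of $\cZ_K$. In what follows $\alpha$ denotes its limit, and we let $\bN\to\infty$ before $K\to\infty$. Put $\varkappa=\int\varphi(\xi)\log\xi\,d\xi$.

We first check that the limit inside $\Upsilon_q$ exists almost surely. By Lebesgue's differentiation theorem and Fubini's theorem, there is some $u\in(0,1)$ such that $h^{-1}\PP(u-h\le Y\le u\mid\Pi)$ has a finite limit almost surely. The points of $\Pi$ above $u$ only contribute a positive factor independent of $h$. Rescaling the other points by $1/u$ proves the assertion.

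The scaled marks $x_\tau/v_j$ with $\tau\le t_j$ converge to a Poisson process of intensity $q_j^\alpha dx/x$ on $(0,1]$, together with an independent Poisson number, of mean $\varkappa q_j^\alpha$, of points above $1$. Each of the latter multiplies $\rho_{K,j}$ by $1-1/q_j$. Restoring the points $\tau\le t_j-K$ changes $\rho_{K,j}$ by $O(K^2e^{-K})$ in mean. The unconditional law of $Y$ is a generalized Dickman law, with density $e^{-\gamma\vartheta}y^{\vartheta-1}/\Gamma(\vartheta)$ on $(0,1]$, where $\vartheta=q^{\alpha-1}$. So $\EE_\alpha\rho_{K,j}\ll1$, and $\rho_{K,j}^\alpha$ is uniformly integrable. Treating $\Theta_K$ in the same way, with $q=1$, we obtain
\begin{equation}\label{top}
\EE_\alpha\rho_{K,j}^\alpha\to e^{-\varkappa(q_j^\alpha-(q_j-1)^\alpha)}\,\Upsilon_{q_j}(\alpha),\qquad\EE_\alpha\Theta_K\to e^{-\varkappa-\gamma}.
\end{equation}

Next we remove the truncations from \eqref{CLK}, using
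$$\int_\R e^{-\alpha x}\big(1-e^{-ye^x}\big)\,dx=\frac{\Gamma(1-\alpha)}\alpha\,y^\alpha\qquad(y\ge0).$$
The range $|x|>L$ contributes $\ll e^{-cL}\EE_\alpha[\Theta_K(1+\rho_K)]$. Since $\mu_1^*<0<\mu_k^*$, the complement of $\cE_{L,K}$ has probability $o_L(1)$, uniformly in $K$. Its contribution is $o_L(1)$ by H\"older's inequality, because $\EE[\Theta_K\mid\cT]\ll\Omega$ and all moments of $\Omega$ are bounded. Hence
\begin{equation}\label{almost}
\frac{\sigma e^IA'(\cW)}{N_1\cdots N_m}\to\frac{e^{-\gamma-\varkappa m^\alpha}\Gamma(1-\alpha)}{\alpha\sqrt{2\pi}}\prod_{q=2}^m\Upsilon_q(\alpha)\cdot\lim_{K\to\infty}\EE_\alpha\frac{F_\cW(\fn_K)}{m^{\alpha\nu_K}},
\end{equation}
where $F_\cW(n)=\int e^z\lambda_\cW(n,z)^\alpha dz$. We have $F_\cW(pn)\le m^\alpha F_\cW(n)$ for every prime $p$. So the last quotient does not increase when a point is added. Its limit therefore exists, and does not depend on the order in which the points are added.

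Insert \eqref{almost} into \eqref{seed}, noting that $DF_{\cW_D}(n)=F_\cW(Dn)$, and let the bounded window increase to $\cW_A$ or $\cW_H$. Dominated convergence justifies both steps, since
$$\lambda_\cW(D\fn_K,z)\,m^{-\nu_K}\ll\tau_m(D)(1+|z|)^k1_{z\le0},$$
and truncation at $-Z$ does not affect the values $z\ge k-Z$. The last factor of \eqref{almost} becomes $c_0^{-1}\lim\EE_\alpha[F_\cW(\fd\fn_K)m^{-\alpha\nu_K}]$.

To compute this limit, keep the points $\tau>0$ with $p(x_\tau)\le y$, and the prime factors of $\fd$ up to $y$. Under $\PP$, the expected number of these points is $l=\log\log y-\varkappa+o(1)$, and the resulting integer equals a given $y$-smooth $n$ with probability $(1+o(1))c_0e^{-l}/n$ as $y\to\infty$. The change of measure from $\PP_\alpha$ to $\PP$ absorbs the power of $m$ and contributes $e^{-(m^\alpha-1)l}$. So our factor equals
$$\lim_{y\to\infty}e^{-m^\alpha l}\sum_{P^+(n)\le y}\frac{F_\cW(n)}n=e^{\varkappa m^\alpha}V_\cW(\alpha).$$
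The terms in $\varkappa$ cancel, and we obtain the stated constant, evaluated at the limit of $\alpha$. It is positive by Theorem \ref{main}.

Finally, each value of $\alpha$ allowed by the hypotheses is the limit along such a sequence, as one sees by multiplying $\ell_1,\dots,\ell_k$ by a large common factor. A diagonal argument then shows that the constant is continuous on the compact set of these values. We may therefore evaluate it at $\alpha(\bN)$ instead of at the limit. This proves Theorem \ref{explicit}. \qed

\end{document}
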